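\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, booktabs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\mathcal{L}_a}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fp}{\mathfrak{p}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[The log-log lower bound for arbitrary mass]{The log-log lower bound on the blow-up rate for the mass-critical Schr\"odinger equation with or without inverse-square potential}
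\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite time blow-up for the focusing mass-critical equation
$$i\partial_tu=\mathcal L_au-|u|^{\frac4d}u,\qquad \mathcal L_a=-\Delta+\tfrac{a}{|x|^2},$$
where $d\geq2$ and $a\geq-\frac{(d-2)^2}{4}$, or $d=1$ and $a=0$. We prove that every finite energy solution which blows up at time $T$ satisfies
$$\limsup_{t\to T}\frac{(T-t)\|\mathcal L_a^{1/2}u(t)\|_{L^2}^2}{\log|\log(T-t)|}\geq c(d,a)>0.$$
There is no restriction on the mass and no symmetry assumption. For $a=0$ this rate is attained by the solutions of Perelman and Merle--Rapha\"el, and the lower bound was previously known for masses close to that of the ground state. We also show that a slowly collapsing solution leaves a rough residue around each point where mass concentrates. As corollaries, we exclude blow-up at the self-similar rate and obtain a gap in the possible decay rates of global solutions.
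\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Main results and applications}

\subsection{Background}
The focusing mass-critical Schr\"odinger equation with inverse-square potential is
\begin{equation}\label{nls}
 i\partial_tu=\la u-|u|^{\frac4d}u,\qquad \la=-\Delta+\frac a{|x|^2},\qquad x\in\R^d.
\end{equation}
Throughout the paper we assume that
\begin{equation}\label{range}
 d\geq2\ \text{ and }\ a\geq-\tfrac{(d-2)^2}4,\qquad\text{or}\qquad d=1\ \text{ and }\ a=0,
\end{equation}
and we write $p=2+\frac4d$. Let $\sigma=\frac{d-2}2-\big[(\frac{d-2}2)^2+a\big]^{1/2}$ if $d\geq2$, and $\sigma=0$ if $d=1$. The operator $\la$ is the self-adjoint operator associated with the form
\begin{equation*}
 Q(f)=\int_{\R^d}|\nabla_\sigma f|^2\dd x,\qquad \nabla_\sigma=\nabla+\frac{\sigma x}{|x|^2}.
\end{equation*}
The form domain $\cH$ is the completion of $\mathcal D$ in the norm $(\|f\|_2^2+Q(f))^{1/2}$, where $\mathcal D=C_c^\infty(\R^d\setminus\{0\})$ for $d\geq2$ and $\mathcal D=C_c^\infty(\R)$ for $d=1$. If $a=0$, then $\cH=H^1$ and $Q(f)=\|\nabla f\|_2^2$.

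By a \emph{solution} we mean a function $u\in C([0,T);\cH)$ which solves \eqref{nls} in $\cH^*$ and conserves the mass and the energy
\begin{equation*}
 M=\|u(t)\|_2^2,\qquad E=\tfrac12Q(u(t))-\tfrac1p\|u(t)\|_p^p.
\end{equation*}
These are the solutions given by the local theory, see \cite{Caz,OSY,Suz}. We say that $u$ \emph{blows up at time $T<\infty$} if $Q(u(t))$ is unbounded on $[0,T)$.

The linear theory of $\la$ is well developed. Strichartz estimates were proved in \cite{BPST,Miz}. Miao, Su and Zheng \cite{MSZ} showed that the stationary wave operators are bounded on $L^q$ and on Sobolev spaces, which transfers many estimates from $-\Delta$ to $\la$. A main purpose of such estimates is the study of nonlinear dynamics. For the mass-critical equation, large data scattering is due to Dodson \cite{Dod} when $a=0$, and it has recently been obtained for the inverse-square potential in \cite{mc26}. Blow-up solutions of minimal mass are studied in \cite{Mer,CG,MNN}, and mass concentration in \cite{MT,Ben}. Much less is known about solutions of large mass.

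A basic question is how slowly a solution can blow up. Scaling and the local theory give the self-similar bound
\begin{equation}\label{selfsim}
 Q(u(t))\gtrsim\frac1{T-t},
\end{equation}
see \cite{CW}. For $a=0$, Fraiman \cite{Fra} and Landman, Papanicolaou, Sulem and Sulem \cite{LPSS} predicted that the generic rate is slightly faster, namely
\begin{equation}\label{loglog}
 \|\nabla u(t)\|_2^2\sim\frac{\log|\log(T-t)|}{T-t}.
\end{equation}
Perelman \cite{Per} constructed such solutions for $d=1$. Merle and Rapha\"el then gave a detailed description of blow-up for masses slightly above the mass of the ground state. In that regime they excluded the self-similar rate \cite{MR04}, proved that \eqref{loglog} is a lower bound for every blow-up solution and is attained on an open set of data \cite{MR06}, and described the profile which remains at time $T$ \cite{MR05}. Their proofs use modulation around the ground state. They also use a spectral property, which is proved for $d=1$ and has been checked with computer assistance in further low dimensions \cite{FMR,YRZ}.

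For large mass there is no profile around which one can linearize. Self-similar blow-up has been excluded for radial solutions with a precompact rescaled orbit \cite{KTV,KVZ}, and Nawa \cite{Naw} has proposed a probabilistic approach to blow-up. To our knowledge, however, no improvement of \eqref{selfsim} was known for general solutions, even when $a=0$. Here we prove that no solution of \eqref{nls} blows up more slowly than \eqref{loglog}.

\subsection{Main results}

\subsection*{Main result 1}
Our first theorem is a lower bound which holds on every time window close to $T$.

\begin{theorem}[The log-log lower bound]\label{thm:main}
Assume \eqref{range}. There is a constant $c=c(d,a)>0$ with the following property. Let $u$ be a solution of \eqref{nls} which blows up at time $T<\infty$. Then there are $t_*<T$ and a constant $C_M$, the latter depending only on $d$, $a$ and $M$, such that
\begin{equation}\label{window}
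 \sup_{t_0\leq t\leq t_1}(T-t)\,Q(u(t))\geq c\log\log\frac{T-t_0}{T-t_1}-C_M
\end{equation}
whenever $t_*\leq t_0<t_1<T$. In particular,
\begin{equation}\label{limsup}
 \limsup_{t\to T}\frac{(T-t)\,Q(u(t))}{\log|\log(T-t)|}\geq c.
\end{equation}
\end{theorem}

\begin{remark}
For $a=0$, the rate in \eqref{limsup} is optimal in every dimension in which the solutions \eqref{loglog} are known to exist. The constant $c$ is independent of the solution, but we do not identify its best value. We also do not claim the lower bound at every single time. By \eqref{window}, it holds at some time of each window $(T-t_0)^2\leq T-t\leq T-t_0$ with $t_0$ close to $T$.
\end{remark}

\subsection*{Proof sketch for Theorem \ref{thm:main}}
We use the self-similar variables $s=-\log(T-t)$ and $y=(x-x_0)/\sqrt{T-t}$, where $x_0$ is a point of mass concentration. Suppose that $(T-t)Q(u)\leq\kappa$ on an $s$-interval of length $S$, and let $L$ be a large multiple of $\sqrt\kappa$. We show that on each $s$-interval of length $6L^2$ the solution sheds an amount of mass at least $e^{-2L^2}$. Since the total mass is finite, this forces $S\leq e^{C\kappa}$, which is \eqref{window}.

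Suppose that less mass is shed. We then reach a contradiction by applying the virial identity twice, with weights of the form $\sqrt{T-t}\,\Phi(|y|)$.

In the region $|y|\geq L$ the mass is small, and the self-similar frame exerts a repulsive force. An iteration with increasingly steep weights shows that the solution is of size $e^{-cL^2}$ on $|y|\sim2L$.

In the region $|y|\leq2L$ the solution is large, and we know nothing about its shape. Here we use a convexity property of exponential moments. For $d=1$ and $g=e^{\beta x/2}u$ one has, formally,
\begin{equation*}
 \frac{\dd^2}{\dd t^2}\int e^{\beta x}|u|^2\dd x=4\beta^2\int|\partial_xg|^2\dd x-\frac43\beta^2\int e^{\beta x}|u|^6\dd x .
\end{equation*}
Far to the left the weight is small. Far to the right $u$ is small unless $\partial_xg$ is large. Therefore the nonlinear term matters only in a layer of width about $1/\beta$, and there it is dominated by the first term as soon as $\beta$ is much larger than the frequency of $u$. The position of this layer plays no role, which is why no symmetry is needed. In higher dimensions the same holds after averaging in time, by the Strichartz estimate. We can take $\beta$ to be a small multiple of $L$. Truncating the weight at $|y|\sim L$ then costs $e^{C\beta L}e^{-cL^2}\ll1$, and convexity shows that there is almost no mass in $|y|\leq3L$. This contradicts the choice of $x_0$.

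Several ideas here come from earlier work. That an exponentially small mass flux causes the log-log law is the mechanism of \cite{Fra,LPSS,MR06}. Exponential weights and convexity were introduced into unique continuation for Schr\"odinger equations by Kenig, Ponce and Vega \cite{KPV} and by Escauriaza, Kenig, Ponce and Vega \cite{EKPV08}. In \cite{EKPV11} they are used to limit the decay of concentration profiles. The plan of combining quantitative unique continuation with a sum over scales follows Tao's work on the Navier--Stokes equations \cite{Tao}, and our exterior iteration is of De Giorgi type. The main new ingredient is the nonlinear Hardy inequality of Lemma \ref{lem:hardy}.

\subsection*{Main result 2}
The mass which is shed stays near the singular point. Our second theorem shows that it is visible at time $T$ whenever the blow-up is slow.

\begin{theorem}[Roughness of the residue]\label{thm:main2}
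Assume \eqref{range}, and let $u$ blow up at time $T<\infty$. Suppose that
$$(T-t)\,Q(u(t))\leq\omega\big(|\log(T-t)|\big)\quad\text{for $t$ close to $T$},$$
where $\omega$ is nondecreasing and $\omega(s)=o(s)$ as $s\to\infty$. Then $|u(t)|^2\dd x$ converges weakly-$*$ as $t\to T$ to a finite measure $\mu$, which has at least one atom. For every atom $x_0$ of $\mu$ there is a constant $C$ such that for all small $\rho>0$,
\begin{equation}\label{rough}
 \mu\big(\{0<|x-x_0|<\rho\}\big)\geq\exp\big(-C\omega(8|\log\rho|)\big).
\end{equation}
\end{theorem}

\begin{remark}
The right side of \eqref{rough} is $\rho^{o(1)}$. Suppose that $u(t)\to u^*$ in $L^2_{\rm loc}$ of a punctured neighborhood of $x_0$. Then H\"older's inequality shows that $u^*$ is not in $L^q$ near $x_0$ for any $q>2$. For log-log solutions with $a=0$ and mass close to that of the ground state, this was proved in a more precise form in \cite{MR05}.
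\end{remark}

\subsection{Applications}

\subsection*{Application 1: Nonexistence of self-similar blow-up}
The log-log law is often stated in terms of the amplitude of the solution. Theorem \ref{thm:main} gives the corresponding lower bound.

\begin{corollary}
Let $u$ blow up at time $T<\infty$. Then $(T-t)Q(u(t))$ is unbounded, and for $p\leq q\leq\infty$,
$$\limsup_{t\to T}\frac{(T-t)\,\|u(t)\|_{q}^{\frac{4}{d(1-2/q)}}}{\log|\log(T-t)|}>0.$$
\end{corollary}

\begin{proof}
By Lemma \ref{lem:conc} below and H\"older's inequality, $Q(u)\leq\|u\|_p^p\leq C(M)\|u\|_q^{4/(d(1-2/q))}$ for $t$ close to $T$. Now use \eqref{limsup}.
\end{proof}

\subsection*{Application 2: A gap in the decay of global solutions}
The potential is homogeneous of degree $-2$, so \eqref{nls} has the pseudo-conformal symmetry. This turns Theorem \ref{thm:main} into a scattering criterion.

\begin{corollary}
Let $u$ be a solution on $[0,\infty)$ with $|x|u(0)\in L^2$. Then either $\|u(t)\|_p^p=O(t^{-2})$ and $e^{it\la}u(t)$ converges in $L^2$ as $t\to\infty$, or
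$$\limsup_{t\to\infty}\frac{t\,\|u(t)\|_p^p}{\log\log t}\geq c(d,a).$$
\end{corollary}

\begin{proof}
Lemma \ref{lem:virial} below, with weights which approximate $|x|^2$, gives $|x|u\in C_tL^2$ and $\frac{\dd^2}{\dd t^2}\||x|u\|_2^2=16E$. Hence, as in \cite[Section 6.7]{Caz},
$$U(t,x)=|t|^{-d/2}e^{i|x|^2/4t}u(-1/t,x/t)$$
is a solution on $[-1,0)$, and $\|U(t)\|_p^p=t^{-2}\|u(-1/t)\|_p^p$. If $Q(U)$ is bounded, then $\|u(t)\|_p^p=O(t^{-2})$ by \eqref{GN}, and $u$ scatters by \eqref{Str}. Otherwise we apply \eqref{limsup} and Lemma \ref{lem:conc} to $U$.
\end{proof}

Section \ref{s:prelim} collects the preliminary facts. In Section \ref{s:selfsim} we introduce the self-similar variables and state the key proposition. It is proved in Sections \ref{s:ext} and \ref{s:int}. Both theorems are deduced in Section \ref{s:proof}, and Appendix \ref{s:app} justifies the virial identity in the energy class.

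We write $X\lesssim Y$ for $X\leq CY$, and $X\sim Y$ for $X\lesssim Y\lesssim X$. From now on, constants depend only on $d$ and $a$ unless we say otherwise. We fix a smooth nonincreasing function $\chi$ on $\R$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. For real $n\geq1$ we put $\Delta_n=\partial_r^2+\frac{n-1}r\partial_r$. Further notation is listed in Table \ref{table}.

\section{Preliminaries}\label{s:prelim}

\subsection{Gagliardo--Nirenberg and Strichartz inequalities}
Let $d\geq2$. By \cite[Theorem 1.1]{MSZ}, there is a unitary operator $W$ on $L^2$ with $\la=W(-\Delta)W^*$, and $W$ and $W^*$ are bounded on $L^q$ when $\max\{0,\frac\sigma d\}<\frac1q<\min\{1,1-\frac\sigma d\}$. Since $\sigma\leq\frac{d-2}2$, this range contains $p$ and $p'$. Hence the following two inequalities, which are classical for $a=0$, hold under \eqref{range}; see also \cite{BPST,Frank,Miz}. First,
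\begin{equation}\label{GN}
 \|f\|_p^p\lesssim\|f\|_2^{4/d}Q(f).
\end{equation}
Second, if $(i\partial_t-\la)z=F_1+F_2$ on a time interval $J$, then
\begin{equation}\label{Str}
 \|z\|_{L^\infty_tL^2_x}+\|z\|_{L^p_{t,x}}\lesssim\inf_{t\in J}\|z(t)\|_2+\|F_1\|_{L^{p'}_{t,x}}+\|F_2\|_{L^1_tL^2_x}.
\end{equation}
We also use the classical Gagliardo--Nirenberg inequality on $\Omega_R=\{R\leq|y|\leq2R\}$,
\begin{equation}\label{GNann}
 \int_{\Omega_R}|f|^p\lesssim\Big(\int_{\Omega_R}|f|^2\Big)^{2/d}\int_{\Omega_R}\big(|\nabla f|^2+R^{-2}|f|^2\big).
\end{equation}

\subsection{Transport and concentration of mass}
Let $\eta$ be real, Lipschitz and compactly supported. Then $\frac{\dd}{\dd t}\|\eta u\|_2^2=4\Im\int\eta\bar u\,\nabla\eta\cdot\nabla_\sigma u$, and therefore
\begin{equation}\label{transport}
 \big|\|\eta u(t')\|_2-\|\eta u(t)\|_2\big|\leq2\|\nabla\eta\|_\infty\int_t^{t'}Q(u(t''))^{1/2}\dd t'',\qquad t<t'.
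\end{equation}
The next lemma is a rough form of the concentration results in \cite{MT,Ben}. We include a proof which covers the whole range \eqref{range}.

\begin{lemma}\label{lem:conc}
There are constants $m_*=m_*(d,a)>0$ and $\kappa_M=\kappa_M(d,a,M)\geq\max\{1,M\}$ with the following property. If $u$ blows up at time $T$, then there is $t_*<T$ such that for $t_*\leq t<T$,
$$Q(u(t))\leq\|u(t)\|_p^p\leq pQ(u(t)),$$
and some ball of radius $\sqrt{\kappa_M(T-t)}$ carries at least the amount $m_*$ of the mass of $u(t)$.
\end{lemma}

\begin{proof}
Fix $t$, let $N^2=Q(u(t))+|E|$, and let $t'>t$ be the first time at which $Q(u(t'))=100N^2$. After scaling we may assume $N=1$. On $[t,t']$ we have $\|u\|_\cH+\|\partial_tu\|_{\cH^*}\leq C(M)$, so $\|u(t')-u(t)\|_2^2\leq C(M)(t'-t)$. By \eqref{GN},
$$\|u(t')-u(t)\|_p^p\leq C(M)(t'-t)^{2/d}.$$
On the other hand, the identity $\|u\|_p^p=\frac p2Q(u)-pE$ gives $\|u(t)\|_p^p\leq2p$ and $\|u(t')\|_p^p\geq49p$. Thus $t'-t\geq c(M)$. Undoing the scaling, we get $(T-t)(Q(u(t))+|E|)\geq c(M)$. For $t$ close to $T$ this gives $(T-t)Q(u(t))\geq c(M)/2$, and the first claim follows from the same identity.

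Let $\sum_j\eta_j^2=1$ be a smooth partition of unity adapted to a lattice of cubes of side $\rho$. Then $\sum_jQ(\eta_ju)\leq Q(u)+C\rho^{-2}M$. By \eqref{GN},
$$Q(u)\leq\|u\|_p^p\lesssim\sum_j\|\eta_ju\|_p^p\lesssim\sup_j\|\eta_ju\|_2^{4/d}\big(Q(u)+\rho^{-2}M\big).$$
The second claim follows by taking $\rho^2=M/Q(u(t))\leq C(M)(T-t)$.
\end{proof}

\subsection{The virial identity}
Let $x_0\in\R^d$ and $r=|x-x_0|$. Let $\phi=\phi(t,r)$ be a real weight which is smooth in $(t,x)$ and compactly supported in $x$, locally uniformly in $t$. We consider two cases.
\begin{itemize}
\item If $x_0=0$, we put $\sigma_*=\sigma$ and $V=0$.
\item If $x_0\neq0$, we assume that $\phi$ vanishes near $x=0$, and we put $\sigma_*=0$ and $V=a|x|^{-2}$.
\end{itemize}
In both cases we write
$$n=d-2\sigma_*,\qquad\partial_*=\partial_r+\frac{\sigma_*}r,$$
and we let $\nabla_T$ be the part of the gradient tangent to the spheres centered at $x_0$. Note that $n\geq2$ if $d\geq2$, and $n=1$ if $d=1$.

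\begin{lemma}\label{lem:virial}
For every solution $u$, the function $\int\phi|u|^2\dd x$ is $C^2$ in time, and
\begin{align*}
 \frac{\dd^2}{\dd t^2}\int\phi|u|^2
 &=\int\phi_{tt}|u|^2+4\phi_{tr}\Im(\bar u\,\partial_*u)+4\phi_{rr}|\partial_*u|^2+\frac{4\phi_r}r|\nabla_Tu|^2\\
 &\quad-\int\big(\Delta_n^2\phi+2\phi_r\partial_rV\big)|u|^2-\frac4{d+2}\int\Delta_d\phi\,|u|^p.
\end{align*}
\end{lemma}

\begin{proof}
See Appendix \ref{s:app}.
\end{proof}

\subsection{A modified Bessel function}
Define $\Theta(\rho)=\int_{-1}^1e^{\rho\xi}\dd\pi_n(\xi)$. Here $\pi_n$ is the probability measure proportional to $(1-\xi^2)^{(n-3)/2}\dd\xi$ if $n\geq2$, and $\pi_1=\frac12(\delta_1+\delta_{-1})$. Then $\Theta$ is even and smooth, $\Theta(0)=1$, and $\Delta_n\Theta=\Theta$. For $\rho\geq0$ we have
\begin{equation}\label{theta1}
 1\leq\Theta\leq e^\rho,\qquad 0\leq\Theta'\leq\min\{1,\rho\}\Theta,\qquad c\,\Theta\leq\Theta''\leq\Theta,\qquad(\Theta')^2<\Theta\Theta''.
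\end{equation}
The lower bound for $\Theta''$ holds because $\Theta''/\Theta$ is positive and tends to $1$ at infinity. The last inequality is the Cauchy--Schwarz inequality. It shows that $\Theta'/\Theta$ is increasing, so that
\begin{equation}\label{theta2}
 \Theta'(\rho)\geq c\,\Theta(\rho)\quad\text{for }\rho\geq1.
\end{equation}
Finally, $\rho\Theta'-\Theta$ increases from $-1$ to $+\infty$ on $[0,\infty)$.

\subsection{A convexity formula}
Let $I\in C^2([s-\ell,s+\ell])$ with $\ell\geq2$, and put
$$G(s')=\frac{\sinh\frac12(\ell-|s'-s|)}{\cosh\frac12\ell}.$$
Two integrations by parts give
\begin{equation}\label{green}
 I(s)+\int_{s-\ell}^{s+\ell}G\,\big(I''-\tfrac14I\big)\dd s'=\frac{I(s-\ell)+I(s+\ell)}{2\cosh\frac12\ell}.
\end{equation}
We have $0\leq G(s')\leq e^{-|s'-s|/2}$, and $G(s')\gtrsim1$ for $|s'-s|\leq1$.

\section{Self-similar variables and quiet solutions}\label{s:selfsim}

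\subsection{The virial identity in self-similar variables}
Given $T$ and $x_0$, we set
$$\tau=T-t=e^{-s},\qquad y=\frac{x-x_0}{\sqrt\tau},\qquad v(s,y)=\tau^{d/4}u(t,x),\qquad w=e^{i|y|^2/8}v.$$
In Sections \ref{s:selfsim}--\ref{s:int} we write $r=|y|$, and $\partial_*$, $\nabla_T$, $\nabla$ act in the variable $y$.

Let $\Phi=\Phi(r)$ be smooth, even and compactly supported, and let $Z=Z(r)$ be smooth, odd and compactly supported. If $x_0\neq0$, we assume that both vanish near the point $y=-x_0/\sqrt\tau$. Put $I(s)=\int\Phi|w|^2\dd y$.

\begin{lemma}
We have
\begin{equation}\label{identity}
 I''-\tfrac14I=\int\fp\dd y-\frac4{d+2}\int\Delta_d\Phi\,|w|^p\dd y+\mathcal V,
\end{equation}
where
\begin{align*}
 \fp&=4\Phi''|\partial_*w|^2+2Z\Re(\bar w\,\partial_*w)+\frac{4\Phi'}r|\nabla_Tw|^2\\
 &\quad+\Big[Z'+\frac{n-1}rZ-\Delta_n^2\Phi+\frac14(r\Phi'-\Phi)\Big]|w|^2.
\end{align*}
Here $\mathcal V=0$ if $x_0=0$, and $\mathcal V=-2a\int\Phi'\,\partial_r\big(|y+x_0/\sqrt\tau|^{-2}\big)|w|^2\dd y$ otherwise.
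\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:virial} to $\phi=\sqrt\tau\,\Phi(|y|)$. The left side is $\tau^{-3/2}(I''-\frac14I)$. We have
$$\phi_t=\frac{r\Phi'-\Phi}{2\sqrt\tau},\qquad\phi_{tt}=\frac{r\Phi'-\Phi+r^2\Phi''}{4\tau^{3/2}},$$
and the radial derivative of $\phi_t$ in the variable $x$ is $r\Phi''/2\tau$. Since
$$4|\partial_*v|^2+2r\Im(\bar v\,\partial_*v)+\tfrac14r^2|v|^2=4|\partial_*w|^2,$$
we obtain \eqref{identity} with $Z=0$. The terms which contain $Z$ have integral zero, because their sum equals $r^{1-d}\partial_r(r^{d-1}Z|w|^2)$.
\end{proof}

\subsection{Quiet solutions}
The next definition describes a solution which sheds almost no mass during a long interval of self-similar time.

\begin{definition}
Let $L\geq1$, $0<\eps<1$ and $\Lambda=e^{L^2}$. A solution $u$ with $M\leq L^2$ is \emph{$(L,\eps)$-quiet at $(\bar s,x_0)$} if for all $|s-\bar s|\leq3L^2$ it is defined and satisfies
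\begin{align}
 &\tau\big(Q(u)+\|u\|_p^p\big)\leq\eps L^2,\label{Q1}\\
 &\int_{\Omega_R}|w|^2\dd y\leq\frac{\eps L^2}{R^2}\quad\text{for }L\leq R\leq\Lambda,\label{Q2}\\
 &x_0=0\quad\text{or}\quad|x_0|\geq\Lambda^2\sqrt\tau.\label{Q3}
\end{align}
\end{definition}

\begin{prop}\label{prop:key}
There are positive constants $\eps$, $c_0$, $L_0$, depending only on $d$ and $a$, such that if $L\geq L_0$ and $u$ is $(L,\eps)$-quiet at $(\bar s,x_0)$, then
$$\int_{|y|\leq3L}|w(\bar s,y)|^2\dd y\leq e^{-c_0L^2}.$$
\end{prop}

In Sections \ref{s:ext} and \ref{s:int} we assume that $u$ is $(L,\eps)$-quiet, and by scaling we take $\bar s=0$. We first fix two constants $c_1$ and $c_2$, then we choose $\eps$ small, and finally $L_0$ large. Implicit constants do not depend on $\eps$ or $L$.

We record three consequences of the definition, valid for $|s|\leq3L^2$ and $L$ large. If $x_0\neq0$, then by \eqref{Q3} the singularity of the potential is at distance at least $\Lambda^2/2$ from the ball $r\leq2\Lambda$. Together with \eqref{Q1} and $M\leq L^2$, this gives in both cases
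\begin{equation}\label{C1}
 \int_{r\leq2\Lambda}\big(|\partial_*v|^2+|\nabla_Tv|^2\big)+\int_{\R^d}|w|^p\leq2\eps L^2,
\end{equation}
and
\begin{equation}\label{C2}
 |\mathcal V|\lesssim\Lambda^{-5}\|\Phi'\|_\infty\qquad\text{if $\Phi$ is supported in }r\leq2\Lambda.
\end{equation}
Since $|\partial_rw|\leq|\partial_*v|+(\frac r4+\frac{|\sigma_*|}r)|w|$, we also get from \eqref{Q2} and \eqref{C1} that
\begin{equation}\label{C3}
 \int_{\Omega_R}\big(|\nabla w|^2+R^2|w|^2+|w|^p\big)\lesssim\eps L^2,\qquad L\leq R\leq\Lambda.
\end{equation}

\section{Proof of the exterior estimate}\label{s:ext}

For $L\leq\lambda\leq2L$ and $1\leq\ell\leq3L^2$, we measure the size of $w$ outside the ball of radius $\lambda$ by
\begin{equation*}
 Y(\lambda,\ell)=\sup_{|s|\leq\ell}\int_{\lambda\leq r\leq\Lambda}\frac rL|w|^2\dd y
 +\sup_{|s|\leq\ell-1}\int_{s-1}^{s+1}\!\!\int_{\lambda\leq r\leq\Lambda}\Big(\frac Lr\Big)^{1+\frac2d}\frac{|\nabla w|^2}{L^2}\dd y\dd s'.
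\end{equation*}
Summing \eqref{C3} over dyadic $R$ gives
\begin{equation}\label{Y0}
 Y(L,3L^2)\lesssim\eps.
\end{equation}
The aim of this section is the following improvement.

\begin{prop}\label{prop:ext}
There is $c_2\in(0,\frac16]$ such that $Y(2L,2L^2)\leq e^{-c_2L^2}$ for all sufficiently small $\eps$ and large $L$.
\end{prop}

We first prove one step of the iteration.

\begin{lemma}\label{lem:step}
There is $c_1>0$ with the following property. Assume that
$$L\leq\lambda<\lambda+4\theta L\leq2L,\qquad2\leq A\leq c_1\theta^{3/2}L^2,\qquad A+1\leq\ell\leq3L^2,$$
and write $Y=Y(\lambda,\ell)$. Then
\begin{equation}\label{step}
 Y(\lambda+4\theta L,\ell-A)\lesssim\theta^{-4}\Big[\big(Y^{2/d}+e^{-A/2}\big)Y+\Lambda^{-1/2}\Big].
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: The weight.} Let $h=\theta L$ and $z=(r-\lambda)/h$. Define
$$\psi(r)=\big(1-\chi(4z)\big)\,e^{-A\chi(z)}\Big(\frac Lr\Big)^{\frac12+\frac1d}.$$
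Let $\Psi$ be the function with $\Psi''=\psi^2$ which vanishes for $r\leq\lambda$. It is convex, so $\Psi\leq(r-\lambda)\Psi'$ for $r\geq\lambda$. Also $\psi^2\leq(L/r)^{1+2/d}$, with equality for $z\geq2$. Hence
\begin{equation}\label{Psi1}
 r\Psi'-\Psi\geq L\Psi',\qquad0\leq\Psi'\lesssim L,\qquad0\leq\Delta_d\Psi\lesssim L/r,
\end{equation}
and
\begin{equation}\label{Psi2}
 \Psi'\gtrsim\theta L\quad\text{for }z\geq3,\qquad\Psi\gtrsim\theta^2Lr\quad\text{for }z\geq4.
\end{equation}
We use \eqref{identity} with
$$\Phi=\Psi\,\chi(r/\Lambda),\qquad Z=4\psi\Big(\psi'+\frac{n-1}{2r}\psi\Big)\chi(r/\Lambda).$$

\emph{Step 2: The quadratic terms.} We have $\sigma_*+\frac{n-1}2=\frac{d-1}2$ and
$$\Delta_n^2\Psi=\Psi''''+\frac{2(n-1)}r\Psi'''+(n-1)(n-3)\Big(\frac{\Psi''}{r^2}-\frac{\Psi'}{r^3}\Big).$$
Completing the square, we find for $r\leq\Lambda$ that
\begin{equation*}
 \fp=4\Big|\psi\,\partial_rw+\Big(\psi'+\frac{d-1}{2r}\psi\Big)w\Big|^2+\frac{4\Psi'}r|\nabla_Tw|^2+(U_1+U_2)|w|^2,
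\end{equation*}
where
$$U_1=2\psi\psi''-2(\psi')^2,\qquad U_2=\frac{(n-1)(n-3)}{r^3}\Psi'+\frac14(r\Psi'-\Psi).$$
By \eqref{Psi1}, $U_2\geq\frac3{16}L\Psi'$ for $L$ large. We estimate $U_1$ in three regions.

For $z\leq1$ we have $|U_1|\lesssim e^{-2A}h^{-2}$.

For $1\leq z\leq2$ we have $U_1=2\psi^2(\log\psi)''\geq-CAh^{-2}\psi^2$. Since $|(\log\psi)'|\lesssim A/h$ for $\frac12\leq z\leq2$, we also have
$$\Psi'(r)\geq\int_{r-h/(2A)}^r\psi^2\gtrsim\frac hA\psi(r)^2.$$
Thus $U_1\geq-CA^2h^{-3}\Psi'\geq-Cc_1^2L\Psi'\geq-\frac1{16}L\Psi'$, if $c_1$ is small.

For $z\geq2$ we have $U_1\geq0$.

Consequently,
$$\int_{r\leq\Lambda}\fp\dd y\geq P-C\theta^{-2}e^{-2A}\int_{0\leq z\leq1}|w|^2\dd y,$$
where
$$P=\int_{r\leq\Lambda}4\Big|\psi\,\partial_rw+\Big(\psi'+\frac{d-1}{2r}\psi\Big)w\Big|^2+\frac{4\Psi'}r|\nabla_Tw|^2+\frac L8\Psi'|w|^2\dd y.$$
For $z\geq4$, \eqref{Psi2} gives $\Psi'/r\gtrsim\theta\psi^2$ and $L\Psi'\gtrsim\theta$, while $|\psi'|+\psi/r\lesssim1$. Therefore
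\begin{equation}\label{Plow}
 P\gtrsim\theta\int_{\lambda+4h\leq r\leq\Lambda}\Big(\frac Lr\Big)^{1+\frac2d}|\nabla w|^2\dd y.
\end{equation}

\emph{Step 3: The error terms.} On $\Omega_\Lambda$ we have
$$|\fp|+|\Delta_d\Phi||w|^p\lesssim\frac L\Lambda\big(|\nabla w|^2+\Lambda^2|w|^2+|w|^p\big).$$
By \eqref{C3} and \eqref{C2}, this region and the term $\mathcal V$ contribute $O(L^3/\Lambda)$ to \eqref{identity}.

Next let $|s|\leq\ell$. Cover $\{\lambda\leq r\leq\Lambda\}$ with bounded overlap by annuli $\Omega_R$ contained in it. The mass of $w$ in $\Omega_R$ is at most $YL/R$. By \eqref{Psi1} and \eqref{GNann},
$$\int_{r\leq\Lambda}\Delta_d\Psi\,|w|^p\lesssim Y^{2/d}\int_{\lambda\leq r\leq\Lambda}\Big(\frac Lr\Big)^{1+\frac2d}\big(|\nabla w|^2+|w|^2\big).$$
We conclude that $I''-\frac14I\geq P-N$ on $[-\ell,\ell]$, where $N\geq0$ and
$$\int_{s-1}^{s+1}N\dd s'\lesssim\theta^{-2}e^{-2A}Y+L^2Y^{1+2/d}+L^3/\Lambda,\qquad|s|\leq\ell-1.$$
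Moreover $\Psi\lesssim Lr$, so that $0\leq I\lesssim L^2Y+L^3/\Lambda$ on $[-\ell,\ell]$.

\emph{Step 4: Conclusion.} For $|s|\leq\ell-A$ we apply \eqref{green} on $[s-A,s+A]$. This gives
$$I(s)+\int_{s-1}^{s+1}P\dd s'\lesssim\theta^{-2}L^2\Big[\big(Y^{2/d}+e^{-A/2}\big)Y+L/\Lambda\Big].$$
Together with \eqref{Psi2} and \eqref{Plow}, this proves \eqref{step}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ext}]
By \eqref{Y0}, $Y(L,3L^2)\leq e^{-\gamma_0}$ with $\gamma_0=\log(1/C\eps)$. Put
$$\gamma_j=\Big(1+\frac1d\Big)^j\gamma_0,\qquad A_j=\frac{4\gamma_j}d,\qquad\theta_j=\frac1{\gamma_j}+\Big(\frac{A_j}{c_1L^2}\Big)^{2/3}.$$
Let $j_*$ be the first index with $\gamma_{j_*}>c_2L^2$. Summing geometric series, we get
$$\sum_{j<j_*}\theta_j\lesssim\gamma_0^{-1}+c_2^{2/3},\qquad\sum_{j<j_*}A_j\lesssim c_2L^2.$$
We fix $c_2\leq\frac16$ so small that, for all small $\eps$, these sums are at most $\frac14$ and $L^2$ respectively. Let
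$$Y_j=Y\Big(L+4L\sum_{i<j}\theta_i,\ 3L^2-\sum_{i<j}A_i\Big).$$
Suppose that $j<j_*$ and $Y_j\leq e^{-\gamma_j}$. We have $(1+\frac2d)\gamma_j\leq L^2/2$, so Lemma \ref{lem:step} gives
$$Y_{j+1}\leq C\gamma_j^4e^{-(1+2/d)\gamma_j}\leq e^{-\gamma_{j+1}},$$
provided that $\eps$ is small. By induction, $Y(2L,2L^2)\leq Y_{j_*}\leq e^{-c_2L^2}$.
\end{proof}

\section{Proof of the interior estimate}\label{s:int}

In this section we prove Proposition \ref{prop:key}. We set
$$\beta=\frac{c_2L}{10},\qquad\rho=\beta r,\qquad b(r)=\frac{\beta\,\Theta'(\rho)}{2\,\Theta''(\rho)}.$$
The constant $c_2$ is now fixed, so $\beta\sim L$. By \eqref{theta1} and \eqref{theta2}, we have $0\leq b\lesssim\beta$, and $b\sim\beta$ for $\rho\geq1$. The positive quantity which the virial identity will provide is
\begin{equation*}
 P(s)=\int_{r\leq3L}\Theta(\rho)\,|\partial_*w+bw|^2\dd y+\beta^2\int_{\rho\leq5}|w|^2\dd y.
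\end{equation*}

\subsection{A nonlinear Hardy inequality}

\begin{lemma}\label{lem:hardy}
Let $\eps$ be small and $L$ large. For every interval $J\subset[-3L^2,3L^2]$ of length $\beta^{-2}$,
$$\int_J\int_{r\leq2L}\Theta(\rho)\,|w|^p\dd y\dd s\lesssim\eps^{\frac1{d+2}}\int_JP\dd s.$$
\end{lemma}

\begin{proof}
Define functions $m$ and $k$ of $\rho\in(0,3\beta L)$ by
$$m(\rho)=\beta\int_J\int_{r=\rho/\beta}|w|^2\dd S\dd s,\qquad k(\rho)=\frac1\beta\int_J\int_{r=\rho/\beta}|\partial_*w+bw|^2\dd S\dd s,$$
where $\dd S$ is the surface measure. Then
$$D:=\int_JP\dd s=\int_0^{3\beta L}\Theta k\dd\rho+\int_0^5m\dd\rho.$$
By \eqref{C1} and $\beta\sim L$,
\begin{equation}\label{small}
 \int_J\int_{\R^d}|w|^p\dd y\dd s+\int_J\int_{r\leq3L}|\partial_*v|^2\dd y\dd s\lesssim\eps.
\end{equation}

\emph{Step 1: Strichartz estimates on shells.} We claim that for integers $2\leq j\leq2\beta L$,
\begin{equation}\label{shell}
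 \Big(\int_J\int_{j\leq\rho\leq j+1}|w|^p\Big)^{2/p}\lesssim e_j:=\int_{j-1}^{j+2}(k+m)\dd\rho,
\end{equation}
and that
\begin{equation}\label{ball}
 \Big(\int_J\int_{\rho\leq4}|w|^p\Big)^{2/p}\lesssim D.
\end{equation}
The spacetime $L^p$ norm is the same in the variables $(t,x)$ and $(s,y)$. By scaling we may assume that $\tau\sim1$ on $J$. Let $\eta=\eta(\rho)$ be a standard cutoff which equals $1$ on $[j,j+1]$ and is supported in $[j-1,j+2]$. We regard it as a function of $(t,x)$. Then
$$(i\partial_t-\la)(\eta u)=-|u|^{4/d}\eta u+F,\qquad F=(i\partial_t\eta+\Delta_x\eta)u+2\nabla_x\eta\cdot\nabla_xu.$$
On the support of $F$ we have $1\leq\rho\leq3\beta L\lesssim\beta^2$. Hence $|\partial_t\eta|+|\Delta_x\eta|\lesssim\beta^2$ and $|\nabla_x\eta|\lesssim\beta$. The vector $\nabla_x\eta$ is radial, and on this support
$$|\partial_rv|\leq|\partial_*w+bw|+\Big(b+\frac r4+\frac{|\sigma_*|}r\Big)|w|\lesssim|\partial_*w+bw|+\beta|w|.$$
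Since $|J|=\beta^{-2}$, it follows that $\|F\|_{L^1_tL^2_x}^2\lesssim\beta^{-2}\|F\|_{L^2_{t,x}}^2\lesssim e_j$. Also $\inf_t\|\eta u(t)\|_2^2\leq e_j$. By \eqref{Str} and \eqref{small},
$$\|\eta u\|_{L^p_{t,x}}\lesssim e_j^{1/2}+\eps^{\frac2{d+2}}\|\eta u\|_{L^p_{t,x}}.$$
For small $\eps$ this proves \eqref{shell}. The same argument, with $\eta=1$ on $[0,4]$ and $\eta$ supported in $[0,5]$, proves \eqref{ball}.

\emph{Step 2: The position of the layer.} Let $\rho_*$ be the smallest number $\rho\geq1$ with $\Theta(\rho)\geq D$. We first estimate the contribution of the region $\rho\leq\rho_*+3$. If $\rho_*>1$, then $\Theta(\rho_*)=D$, so $\Theta\leq e^3D$ in this region, and \eqref{small} applies. If $\rho_*=1$, we combine \eqref{ball} with \eqref{small}. In both cases,
\begin{equation}\label{inner}
 \int_J\int_{\rho\leq\rho_*+3}\Theta\,|w|^p\lesssim\eps^{\frac2{d+2}}D.
\end{equation}
We may therefore assume that $\rho_*+3\leq2\beta L$. We claim that
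\begin{equation}\label{start}
 \int_{\rho_*}^{\rho_*+1}\Theta m\dd\rho\lesssim D.
\end{equation}
If $\rho_*=1$, this follows from the definition of $D$. Let $\rho_*>1$. Since $\Re(\bar w\,\partial_*w)=\Re(\bar v\,\partial_*v)$, we have the pointwise bound
$$b|w|\leq|\partial_*w+bw|+|\partial_*v|.$$
We square it, integrate over the shell $\rho_*\leq\rho\leq\rho_*+1$ and over $J$, and use $b\sim\beta$ and \eqref{small}. This gives $\int_{\rho_*}^{\rho_*+1}m\lesssim D/\Theta(\rho_*)+\eps\lesssim1$. As $\Theta\sim D$ on this shell, \eqref{start} follows.

\emph{Step 3: Decay beyond the layer.} We have
$$\partial_r\big(r^{\frac{d-1}2}w\big)+\Big(b-\frac{n-1}{2r}\Big)r^{\frac{d-1}2}w=r^{\frac{d-1}2}(\partial_*w+bw).$$
Taking norms in $L^2(J\times\mathbb S^{d-1})$, we get for almost every $\rho\geq1$
$$(\sqrt m)'+\Big(\frac{\Theta'}{2\Theta''}-\frac{n-1}{2\rho}\Big)\sqrt m\leq\sqrt k.$$
Since $\Theta''\leq\Theta$, this implies
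$$(\sqrt{\Theta m})'\leq\frac{n-1}{2\rho}\sqrt{\Theta m}+\sqrt{\Theta k}.$$
By \eqref{start}, there is $\rho_1\in[\rho_*,\rho_*+1]$ with $\Theta(\rho_1)m(\rho_1)\lesssim D$. We integrate from $\rho_1$, and we use $\rho/\rho_1\leq1+\rho-\rho_*$ and $\int\Theta k\leq D$. This gives
$$\Theta(\rho)m(\rho)\lesssim D(1+\rho-\rho_*)^n,\qquad\rho_*+1\leq\rho\leq3\beta L.$$
Let $\rho_*+2\leq j\leq2\beta L$. By \eqref{theta2}, $\Theta(j)\geq e^{c(j-\rho_*)}D$. Hence
\begin{equation}\label{ej}
 \Theta(j)e_j\lesssim D(1+j-\rho_*)^n,\qquad e_j\lesssim(1+j-\rho_*)^ne^{-c(j-\rho_*)}.
\end{equation}

\emph{Step 4: Summation.} By \eqref{small} and \eqref{shell},
$$\int_J\int_{j\leq\rho\leq j+1}|w|^p\lesssim\min\big\{\eps,e_j^{1+\frac2d}\big\}\leq\eps^{\frac1{d+2}}e_j^{1+\frac1d}.$$
Using \eqref{ej}, we obtain
$$\sum_{\rho_*+2\leq j\leq2\beta L}\int_J\int_{j\leq\rho\leq j+1}\Theta\,|w|^p\lesssim\eps^{\frac1{d+2}}D\sum_{j\geq\rho_*}(1+j-\rho_*)^{2n}e^{-\frac cd(j-\rho_*)}\lesssim\eps^{\frac1{d+2}}D.$$
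Together with \eqref{inner}, this proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
We use \eqref{identity} with
$$\Phi=\Theta(\beta r)\,\chi\Big(\frac r{3L}\Big),\qquad Z=2\beta^3\Theta'(\beta r)\,\chi\Big(\frac r{3L}\Big).$$
For $r\leq3L$ we have $\Delta_n^2\Phi=\beta^4\Theta$ and $Z'+\frac{n-1}rZ=2\beta^4\Theta$. Completing the square gives
\begin{equation*}
 \fp=4\beta^2\Theta''|\partial_*w+bw|^2+\frac{4\Phi'}r|\nabla_Tw|^2+\Big[\beta^4\Big(\Theta-\frac{(\Theta')^2}{\Theta''}\Big)+\frac14(\rho\Theta'-\Theta)\Big]|w|^2.
\end{equation*}
The function $\Theta-(\Theta')^2/\Theta''$ is continuous and positive. The function $\rho\Theta'-\Theta$ is at least $-1$, and it is positive outside a fixed interval. For $L$ large, the bracket is therefore nonnegative, and it is at least $c\beta^4$ for $\rho\leq5$. Hence
$$\int_{r\leq3L}\fp\dd y\geq c\beta^2P.$$
By \eqref{theta1}, we also have $\Delta_d\Phi\lesssim\beta^2\Theta$ for $r\leq3L$. In the region $2L\leq r\leq6L$, all coefficients in \eqref{identity} are $O(L^4e^{6\beta L})$. Using \eqref{C2} for the term $\mathcal V$, we arrive at
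\begin{equation}\label{conv}
 I''-\tfrac14I\geq c\beta^2P-N_1-N_2,
\end{equation}
where
\begin{align*}
 N_1&=C\beta^2\int_{r\leq2L}\Theta\,|w|^p,\\
 N_2&=CL^4e^{6\beta L}\Big(\Lambda^{-5}+\int_{2L\leq r\leq6L}|\nabla w|^2+|w|^2+|w|^p\Big).
\end{align*}

Choose $\ell\in[L^2,2L^2]$ which is an integer multiple of $\beta^{-2}$. We insert \eqref{conv} into \eqref{green} with $s=0$. By Proposition \ref{prop:ext} and \eqref{GNann},
$$\int_{-\ell}^\ell GN_2\dd s\lesssim L^6e^{6\beta L}e^{-c_2L^2}.$$
To treat $N_1$, divide $[-\ell,\ell]$ into intervals $J$ of length $\beta^{-2}$. If $J$ does not contain $\pm\ell$, then $\max_JG\leq3\min_JG$. For small $\eps$, Lemma \ref{lem:hardy} then gives
$$\int_JGN_1\dd s\leq c\beta^2\int_JGP\dd s,$$
with $c$ as in \eqref{conv}. On the two remaining intervals we have $G\lesssim e^{-\ell/2}$, so $\int_JGN_1\lesssim L^2e^{6\beta L}e^{-\ell/2}$ by \eqref{small}. Finally, $I(\pm\ell)\leq Me^{6\beta L}\leq L^2e^{6\beta L}$. Since $6\beta L=\frac35c_2L^2$ and $\ell/2\geq c_2L^2$, we conclude that
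$$\int_{r\leq3L}|w(0,y)|^2\dd y\leq I(0)\lesssim L^6e^{-\frac25c_2L^2}.$$
This proves Proposition \ref{prop:key} with $c_0=c_2/3$.\hfill\qedsymbol

\section{Proof of the main results}\label{s:proof}

We first restate Proposition \ref{prop:key} as a lower bound for the mass which is shed.

\begin{lemma}\label{lem:shed}
For each $m_0>0$ there is a large constant $K=K(d,a,m_0)$ with the following property. Let $\kappa\geq\max\{1,M\}$, $L^2=K\kappa$ and $\bar\tau=e^{-\bar s}$, and let $\mu$ be a finite measure on $\R^d$. Assume that for $|s-\bar s|\leq3L^2$ and all real, compactly supported Lipschitz functions $\eta$,
\begin{equation}\label{hyp}
 \tau\big(Q(u(t))+\|u(t)\|_p^p\big)\leq\kappa,\qquad\big|\|\eta u(t)\|_2-\|\eta\|_{L^2(\mu)}\big|\leq6\sqrt{\kappa\tau}\,\|\nabla\eta\|_\infty.
\end{equation}
Assume also that $x_0=0$ or $|x_0|\geq e^{4L^2}\sqrt{\bar\tau}$, and that $\mu(\{|x-x_0|\leq2L\sqrt{\bar\tau}\})\geq m_0$. Then
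\begin{equation}\label{shed}
 \mu\big(\big\{e^{-2L^2}\sqrt{\bar\tau}\leq|x-x_0|\leq e^{3L^2}\sqrt{\bar\tau}\big\}\big)>e^{-2L^2}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that \eqref{shed} fails. Let $|s-\bar s|\leq3L^2$, so that $e^{-3L^2/2}\leq\sqrt{\tau/\bar\tau}\leq e^{3L^2/2}$, and let $L\leq R\leq\Lambda$. Choose $0\leq\eta\leq1$ which equals $1$ for $R\leq|y|\leq2R$, is supported in $R/2\leq|y|\leq4R$, and satisfies $|\nabla_x\eta|\leq2/(R\sqrt\tau)$. Its support lies in the annulus in \eqref{shed}. By \eqref{hyp},
$$\|w(s)\|_{L^2(\Omega_R)}\leq\Lambda^{-1}+12\sqrt\kappa/R\leq13\sqrt\kappa/R.$$
If $K\geq\max\{169/\eps,L_0^2\}$, it follows that $u$ is $(L,\eps)$-quiet at $(\bar s,x_0)$, and Proposition \ref{prop:key} applies.

Now use \eqref{hyp} at $s=\bar s$, with $0\leq\eta\leq1$ equal to $1$ for $|y|\leq2L$, supported in $|y|\leq3L$, and with $|\nabla_x\eta|\leq1/(L\sqrt{\bar\tau})$. Since $L^2\geq K$, we get
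$$\sqrt{m_0}\leq e^{-c_0K/2}+6K^{-1/2}.$$
This is false for large $K$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $t_*$, $m_*$ and $\kappa_M$ be as in Lemma \ref{lem:conc}, and let $K=K(d,a,m_*)$. Given $t_*\leq t_0<t_1<T$, let $s_0<s_1$ be the corresponding self-similar times. Put
$$\kappa=\kappa_M+(1+p)\sup_{t_0\leq t\leq t_1}(T-t)Q(u(t)),\qquad L^2=K\kappa,\qquad\mu=|u(t_1)|^2\dd x.$$
By Lemma \ref{lem:conc} and \eqref{transport}, the bounds \eqref{hyp} hold for $s_0\leq s\leq s_1$. Moreover, there is a point $x_1$ such that
$$\mu\big(\big\{|x-x_1|\leq L\sqrt{T-t_1}\big\}\big)\geq m_*.$$

Consider the times
$$\bar s_j=s_0+12jL^2,\qquad1\leq j\leq j_0=\Big\lfloor\frac{s_1-s_0}{12L^2}\Big\rfloor-1.$$
Consecutive values of $\sqrt{\bar\tau_j}=e^{-\bar s_j/2}$ differ by the factor $e^{6L^2}$. Hence, for all $j$ with at most one exception,
$$|x_1|\leq L\sqrt{\bar\tau_j}\qquad\text{or}\qquad|x_1|\geq e^{4L^2}\sqrt{\bar\tau_j}.$$
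Lemma \ref{lem:shed} applies at $\bar s_j$, with $x_0=0$ in the first case and $x_0=x_1$ in the second. For each of the two centers, the annuli in \eqref{shed} are pairwise disjoint. Therefore $(j_0-1)e^{-2L^2}\leq2M$. Since $M\leq L^2$ and $L$ is large,
$$\log\frac{T-t_0}{T-t_1}=s_1-s_0\leq12L^2\big(2Me^{2L^2}+3\big)\leq e^{3K\kappa}.$$
This is \eqref{window}, with $c=(3K(1+p))^{-1}$ and $C_M=\kappa_M$. To obtain \eqref{limsup}, take $T-t_1=(T-t_0)^2$ and let $t_0\to T$.\hfill\qedsymbol

\subsection{Proof of Theorem \ref{thm:main2}}
For $t$ close to $T$, the hypothesis gives
$$\delta(t):=\int_t^TQ(u(t'))^{1/2}\dd t'\leq\int_s^\infty\omega(s')^{1/2}e^{-s'/2}\dd s'<\infty.$$
For $\varphi\in C_c^1$ we have $|\frac{\dd}{\dd t}\int\varphi|u|^2|\leq2\|\nabla\varphi\|_\infty(MQ(u))^{1/2}$, which is integrable up to $T$. Hence the limit $\mu$ exists. Letting $t'\to T$ in \eqref{transport}, we get
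\begin{equation}\label{limit}
 \big|\|\eta u(t)\|_2-\|\eta\|_{L^2(\mu)}\big|\leq2\delta(t)\|\nabla\eta\|_\infty.
\end{equation}
Since $\delta(t)\to0$, Lemma \ref{lem:conc} and \eqref{limit} show that there are arbitrarily small balls of $\mu$-measure at least $m_*/4$. Their centers are bounded, because $\mu$ is finite. Any limit point of the centers is an atom.

Let $x_0$ be an atom, $m_0=\mu(\{x_0\})$ and $K=K(d,a,m_0)$. For small $\rho$, put
$$\bar s=4|\log\rho|,\qquad\kappa=(1+p)\,\omega(2\bar s),\qquad L^2=K\kappa.$$
As $\rho\to0$, we have $\kappa\to\infty$ by Theorem \ref{thm:main}, and $L^2=o(\bar s)$ by hypothesis. Thus for $|s-\bar s|\leq3L^2$,
$$\delta(t)\leq2\sqrt{\kappa\tau}+\int_{2\bar s}^\infty\sqrt{s'}\,e^{-s'/2}\dd s'\leq3\sqrt{\kappa\tau}.$$
By \eqref{limit} and Lemma \ref{lem:conc}, the bounds \eqref{hyp} hold. Also $e^{4L^2}\sqrt{\bar\tau}=\rho^{2-o(1)}$. For small $\rho$ this is less than $\rho$, and it is less than $|x_0|$ if $x_0\neq0$. Hence Lemma \ref{lem:shed} applies, and the annulus in \eqref{shed} lies in $\{0<|x-x_0|<\rho\}$. This proves \eqref{rough} with $C=2K(1+p)$.\hfill\qedsymbol

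\appendix
\section{}\label{s:app}

\begin{proof}[Proof of Lemma \ref{lem:virial}]
Let $X=2\nabla\phi\cdot\nabla+\Delta\phi$. This skew-symmetric operator is bounded from $\cH$ to $L^2$, because $|\nabla\phi|\lesssim_\phi|x|$. Since multiplication by $\phi$ preserves $\cH$,
\begin{equation}\label{first}
 \frac{\dd}{\dd t}\int\phi|u|^2=\int\phi_t|u|^2+\Im\langle Xu,u\rangle,\qquad\langle f,g\rangle=\int f\bar g.
\end{equation}

\emph{The linear commutator.} Fix $t$, and define the bounded Hermitian form on $\cH$
$$q(f)=\int4\phi_{rr}|\partial_*f|^2+\frac{4\phi_r}r|\nabla_Tf|^2-\big(\Delta_n^2\phi+2\phi_r\partial_rV\big)|f|^2.$$
For $f\in\mathcal D$, the usual integration by parts gives
\begin{equation}\label{comm}
 2\Re\langle Xf,\la f\rangle=q(f).
\end{equation}
When $x_0=0$, one writes $f=r^{-\sigma}g$ for this computation. Then $\la$ and $X$ become $-\Delta_n-r^{-2}\Delta_{\mathbb S^{d-1}}$ and $2\phi_r\partial_r+\Delta_n\phi$, acting in $L^2(r^{n-1}\dd r\dd\omega)$.

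We extend \eqref{comm} to $f\in D(\la)$. The unitary group $U_h=e^{hX}$ is induced by the flow of $2\nabla\phi$. This flow fixes the origin, so $U_h$ preserves $\mathcal D$. On $\mathcal D$ we have $\frac{\dd}{\dd h}Q(U_hf)=q(U_hf)$. By Gronwall's inequality and density, $U_h$ is a strongly continuous group on $\cH$, and the polarized forms satisfy
$$Q(U_hf,f)-Q(f,U_{-h}f)=\int_0^hq(U_{h'}f,U_{h'-h}f)\dd h',\qquad f\in\cH.$$
For $f\in D(\la)$, the left side equals $\langle U_hf,\la f\rangle-\langle\la f,U_{-h}f\rangle$. Dividing by $h$ and letting $h\to0$ gives \eqref{comm}.

\emph{A truncated nonlinearity.} For $j\geq1$ and $z\in\mathbb C$, let
$$F_j(z)=\min\{j,|z|^{4/d}\}z,\qquad H_j(z)=\int_0^{|z|}F_j(\xi)\dd\xi.$$
Choose $f_j\in D(\la)$ with $f_j\to u(0)$ in $\cH$. Since $F_j$ is Lipschitz on $L^2$, the problem $i\partial_tu_j=\la u_j-F_j(u_j)$, $u_j(0)=f_j$, has a solution in $C(\R;D(\la))\cap C^1(\R;L^2)$. It conserves the mass and the energy $\frac12Q(u_j)-\int H_j(u_j)$; see \cite[Theorem 3.3.1]{Caz}. For $u_j$ we may differentiate \eqref{first} and use \eqref{comm}. This gives the identity of Lemma \ref{lem:virial}, with its last term replaced by
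$$-2\int\Delta\phi\,\big(\bar u_jF_j(u_j)-2H_j(u_j)\big).$$

\emph{Passage to the limit.} Let $T'<T$. On $[0,T']$ we have $u\in L^p_{t,x}$ and $F_j(u)\to|u|^{4/d}u$ in $L^{p'}_{t,x}$. Also $|F_j(z)-F_j(z')|\lesssim(|z|+|z'|)^{4/d}|z-z'|$, uniformly in $j$. We apply \eqref{Str} successively on finitely many intervals on which $\|u\|_{L^p_{t,x}}$ is small, and we obtain $u_j\to u$ in $C([0,T'];L^2)$. By the conservation of energy and \eqref{GN},
$$Q(u_j)\leq C(u,T')+C\|u_j-u\|_2^{4/d}Q(u_j-u).$$
Hence $Q(u_j)$ is bounded for large $j$, and $u_j\to u$ in $C([0,T'];L^p)$. Using the conservation of energy again, we get $Q(u_j(t))\to Q(u(t))$. Thus $u_j(t)\to u(t)$ in $\cH$ for every $t\in[0,T']$, and we can pass to the limit in the time-integrated identity. The right side of the limiting identity is continuous in $t$, which completes the proof.
\end{proof}

\begin{table}[ht]
\centering
\caption{Frequently used symbols.}\label{table}
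\begin{tabular}{ll}
\toprule
Notation & Description\\
\midrule
$p$ & $2+\frac4d$\\
$Q$, $\cH$ & The quadratic form of $\la$ and its domain\\
$\sigma_*$ & $\sigma$ if $x_0=0$, and $0$ if $x_0\neq0$\\
$n$, $\partial_*$ & $n=d-2\sigma_*$ and $\partial_*=\partial_r+\sigma_*/r$\\
$\tau$, $s$, $y$ & $\tau=T-t=e^{-s}$ and $y=(x-x_0)/\sqrt\tau$\\
$v$, $w$ & $v=\tau^{d/4}u$ and $w=e^{i|y|^2/8}v$\\
$\Omega_R$ & $\{R\leq|y|\leq2R\}$\\
$\Lambda$, $\beta$ & $\Lambda=e^{L^2}$ and $\beta=c_2L/10$\\
$\Theta$ & The even solution of $\Delta_n\Theta=\Theta$ with $\Theta(0)=1$\\
$Y(\lambda,\ell)$ & The exterior size of $w$, see Section \ref{s:ext}\\
\bottomrule
\end{tabular}
\end{table}

\end{document}
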